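# Powers of Hamilton cycles in Kneser graphs: Katona's conjecture for all large k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katona conjectured that the $k$-subsets of an $n$-set can be ordered cyclically so that any $\lfloor n/k\rfloor-1$ consecutive sets are pairwise disjoint. We prove this for every $k$ above an absolute constant and every $n$. We also prove it asymptotically, uniformly in all $k$. In particular, the Kneser graph $K(n,k)$ contains the $\ell$-th power of a Hamilton cycle whenever $n\ge C\ell k$.

## 1. Introduction

For $n\ge 2k$, let $w(n,k)$ be the largest $s$ such that the $k$-subsets of an $n$-set have a cyclic ordering in which any $s$ consecutive sets are pairwise disjoint. Such an ordering is the $(s-1)$-th power of a Hamilton cycle in the Kneser graph $K(n,k)$. Clearly $w(n,k)\le\lfloor n/k\rfloor$.

**Conjecture** (Katona [10]; see [11, 13]). $w(n,k)\ge\lfloor n/k\rfloor-1$. Equivalently, $K(n,k)$ contains the $\ell$-th power of a Hamilton cycle whenever $n\ge(\ell+2)k$.

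Bellmann and Schülke [2] quote a stronger form, with $n\ge(\ell+1)k+1$ and finitely many exceptions. The two bounds agree when $k\mid n$. They also pose the weaker problem of showing that $n\ge c_\ell k$ suffices for some constant $c_\ell$.

**Previous results.**

- The conjecture holds for $k=2$, by Katona [10] and Brualdi, Kiernan, Meyer and Schroeder [3]. See also Kamat and Misra [9].
- For $n<4k$ it asks at most for a Hamilton cycle. This exists by Chen [5] for $n\ge3k$, and Merino, Mütze and Namrata [13] settled Hamiltonicity for all $n$.
- For general $k$, the best lower bounds I know have order $n/k^2$; see Mammoliti [11].
- Bellmann and Schülke [2] found almost spanning clique factors when $n$ is linear in $k$. To my knowledge, no linear bound was known even for the square of a Hamilton cycle.

**New results.**

**Theorem 1.** There is an absolute constant $k_0$ such that $w(n,k)\ge\lfloor n/k\rfloor-1$ for all $k\ge k_0$ and all $n\ge 2k$.

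Equality holds when $k\mid n$, since $w=n/k$ would force the ordering to have period $n/k$.

**Theorem 2.** $w(n,k)=(1-o(1))\,n/k$ as $n/k\to\infty$, uniformly in $k\ge1$.

Hence there is an absolute constant $C$ such that $n\ge C\ell k$ guarantees the $\ell$-th power of a Hamilton cycle, for all $k$ and $\ell$. This settles the problem of Bellmann and Schülke. I do not prove the exact conjecture for $3\le k<k_0$, nor the stronger form when $k\nmid n$, and I have not computed $k_0$.

**Method.** The starting point is the round-robin ordering of $E(K_{2n})$ that Kamat and Misra [9] use to prove an Erdős–Ko–Rado theorem for matchings. It is a concatenation of matchings in which each point moves by at most one place from one matching to the next. These matchings are the rotations of a single one, formed by the pairs $\{i+j,i-j\}$ of a reflection.

We keep the first feature throughout, and the second when $n$ is large. There we place a $k$-set next to its mirror image. Swapping the two points of any reflection pair gives another set next to its mirror image. Modulo the dihedral group, these two positions therefore choose a single orbit from an exponentially long list, independently of all other positions. Using every orbit exactly once becomes a bipartite matching problem.

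We also use odometer orderings, as Mammoliti [12] does for multipartite hypergraphs, and absorbers in the spirit of Rödl, Ruciński and Szemerédi [14].

## 2. Tools

In Sections 2–5 put
$$m=\lfloor n/k\rfloor,\qquad N=\binom nk,\qquad h=\lfloor k/30\rfloor .$$
We may assume $m\ge3$. Asymptotics are for $k\to\infty$, uniformly in $n$, and "whp" means with probability $1-o(1)$. Besides the inequalities of Chernoff and McDiarmid, we use the following.

**(T1) Rare events.** Suppose events are revealed in turn, and the $i$-th has conditional probability at most $p_i$ given the past. Then at least $r$ of them occur with probability at most $(\sum p_i)^r/r!$.

**(T2) Local lemma.** Suppose each bad event depends on at most four of a family of independent variables. If, for each variable, the bad events depending on it have total probability at most $1/16$, then all bad events can be avoided.

**(T3) Matrix Chernoff bound [15].** Let $Z$ be a sum of independent positive semidefinite $d\times d$ matrices of norm at most $\beta$, with $\|\mathbb EZ\|\le\sigma$. Then $\Pr(\|Z\|\ge(1+\eta)\sigma)\le d\exp(-\eta^2\sigma/3\beta)$ for $0<\eta\le1$.

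**(T4) Pseudorandom matchings [6].** There is $\gamma>0$ such that the following holds for large $\Delta$. Let $H$ be a 4-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^\gamma)$ edges. Take at most $\exp(\Delta^\gamma)$ vertex sets $U$, each of size at least $\Delta/3$ and consisting of vertices of degree at least $\Delta-\Delta^{3/4}$. Then some matching misses at most $\Delta^{-\gamma}|U|$ vertices of each $U$. (Apply [6, Theorem 1.2] with $\delta=1/2$ and weights $|e\cap U|$.)

**(T5) Margulis–Gabber–Galil expanders [7; 8, Theorem 8.2].** The 8-regular multigraph on $\mathbb Z_n^2$ joining $(y,z)$ to $(y\pm2z,z)$, $(y\pm(2z+1),z)$, $(y,z\pm2y)$ and $(y,z\pm(2y+1))$ has second eigenvalue at most $5\sqrt2$.

**Lemma 3.** Let $|S|=|V|$ and $0<\varepsilon<1/2$. For $s\in S$, let $P_s$ be a probability distribution on a set containing $V$. Suppose that

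1. $P_s(V)\ge1-\varepsilon$ for all $s$;
2. $|\sum_sP_s(v)-1|\le\varepsilon$ for all $v\in V$;
3. $\sum_s\min\{P_s(X),1-P_s(X)\}\ge3\varepsilon|X|$ for all $X\subseteq V$ with $|X|\le|V|/2$.

Then there is a bijection $s\mapsto v_s$ from $S$ to $V$ with $P_s(v_s)>0$ for all $s$.

*Proof.* Otherwise Hall's theorem gives $T\subseteq S$ and $X\subseteq V$ with $|T|+|X|=|V|+1$ and $P_s(X)=0$ for $s\in T$. If $|X|\le|V|/2$, then
$$|X|-1=\sum_{s\notin T}P_s(X)+\sum_{s\notin T}(1-P_s(X))\ge(1-\varepsilon)|X|+3\varepsilon|X|,$$
which is false. Otherwise $Y=V\setminus X$ has size $|T|-1\le|V|/2$, and
$$(1+\varepsilon)|Y|\ge\sum_{s\in T}P_s(Y)+\sum_{s\notin T}P_s(Y)\ge(1-\varepsilon)|T|+(3\varepsilon|Y|-\varepsilon|T|),$$
which is also false. ∎

## 3. Rounds and gadgets

A sequence of $k$-sets is *good* if any two occurrences of a point are at distance at least $m-1$. We need a good cyclic sequence containing every $k$-set exactly once.

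A *round* is a list of $m$ disjoint $k$-sets, its *columns*. We often write it as a $k\times m$ array. A concatenation of rounds is good if no point moves more than one column to the left between consecutive rounds. The following moves are therefore legal, also simultaneously in different rows:

- swapping two adjacent entries of a row;
- rotating an interval of a row one place to the left;
- replacing entries by points absent from the round.

We use the *odometer*, a cyclic ordering of $\mathbb Z_b^d$ in which each step adds 1 to one coordinate. At step $t$ this is coordinate $\min(d,\nu+1)$, where $b^\nu$ is the largest power of $b$ dividing $t$.

**Shaking.** A point *rests* in a round if it occupies the same column in the previous and next rounds. To *shake* an interval of columns, choose for each two adjacent columns $h$ pairs of resting points, one point from each column, with all pairs disjoint. Each pair may then be swapped or not. If no point is used in two consecutive rounds, every outcome is good.

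The sets that can appear at a position are its *candidates*. If $8h$ resting points are available in each column, the pairs can be chosen greedily, even when a round must avoid the points used in three other rounds.

**Lemma 4 (connectors).** Any round $F$ can be joined to any round $F'$ by a good sequence of exactly $km^2+1$ rounds, starting with $F$ and ending with $F'$. When this sequence is placed between copies of $F$ and $F'$, every column has at least $k-6$ available resting points. Any shaking that uses available points satisfies the following.

(a) Each $k$-set is a candidate at no more than $k+1$ positions.

(b) A candidate in column $j$ has at least $k-2h-3$ points in the $j$-th columns of $F$ and $F'$, and at least $k-3$ points in their columns $j-1,j,j+1$.

*Proof.* Pair the points lying only in $F$ with those lying only in $F'$. These pairs and the common points are the edges of a $k$-regular bipartite multigraph between the columns of $F$ and those of $F'$. Decompose it into $k$ perfect matchings, and use these as rows. Each row of $F$ can now be turned into the corresponding row of $F'$ by one replacement step and at most $\binom m2$ adjacent swaps.

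Treat the rows one at a time, in $k$ phases of $m^2$ steps. In each phase choose three other rows as a clock. One stays fixed, and two rotate according to the odometer on $\mathbb Z_m^2$, returning to their initial state. Declare unavailable the row being treated, the clock rows, and the rows changed in the preceding step.

Within a phase, the three clock points of a candidate determine its column and its round. This gives (a). At any time all but three rows are as in $F$ or as in $F'$, which gives (b). ∎

Fix disjoint *parts* $X_1,\dots,X_m,Y_1,\dots,Y_m$ with $|X_i|=\lfloor k/3\rfloor$ and $|Y_i|=k-|X_i|$. We form rounds from an upper line of $X$'s and a lower line of $Y$'s. Put $A_i=X_i\cup Y_i$ and $C_i=X_{i+1}\cup Y_i$.

**The switch.** With $F=(A_1,\dots,A_m)$, both of the sequences
$$F,\ A_1,\dots,A_m,\ F\qquad\text{and}\qquad F,\ C_1,\dots,C_{m-1},\ F$$
are good. Call them the *long* and *short* states. In both, the first occurrence of a $Y$-point and the last occurrence of an $X$-point are at distance at least $m$ from its other occurrences. We may therefore shake the first $F$ with $Y$-points and the last $F$ with $X$-points. The middle is not shaken.

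**The exchange.** Keep the lower line fixed, and use the three upper lines
$$(X_1,\dots,X_m),\qquad(X_2,\dots,X_m,Z),\qquad(X_3,\dots,X_m,X_2,X_1).$$
This sequence is good for every $\lfloor k/3\rfloor$-subset $Z$ of $X_1\cup X_2$. Indeed, points of $X_1$ occur only at positions $1,2m,3m$, and points of $X_2$ only at positions $2,m+1,2m,3m-1$. Position $2m$ is the *exchange position*. All other positions are shaken with $Y$-points.

## 4. Proof of Theorem 1 for $n\le2^{\sqrt k}$

Put $D=2^h$. In this range $n=D^{o(1)}$ and $\log_2N\le k^{3/2}$.

### 4.1 A random template

Choose $0\le r<m$ with $m\mid N+r$. Arrange $r$ short switches and $t$ exchanges cyclically, joined by connectors, with $t$ maximal subject to the length being at most $N$. Reach length exactly $N$ by repeating the last round of one exchange $n^{O(1)}$ times. Then $p=t/N$ satisfies $n^{-O(1)}\le p\le1/k$.

Call the middle sets of the switches *pinned*. At each exchange position $s$, fix $h$ disjoint pairs between $X_1$ and $X_2$, and let $Z$ arise from $X_1$ by swapping any of them. This gives a list $L_s$ of $D$ sets.

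Shake all other positions. Split each shaken interval into *clusters* of two or three adjacent columns, and ignore pairs joining different clusters. In a cluster of three columns, match the left pairs with the right pairs and swap matched pairs together. Each cluster now has $D$ *options*, and no set occurs twice among the options of one cluster.

Relabel the gadgets, together with their pairs, by independent uniform permutations. Then choose the connectors and their shaking data uniformly among all possibilities. The resulting distribution is invariant under relabelling. Group each gadget with the following connector. These groups have length $n^{O(1)}$, and fall into three classes of mutually independent groups.

Whp the pinned sets are distinct and the following hold.

**(A1)** Every $k$-set lies in $(1\pm D^{-1/3})(1-p)D$ options and in $(1\pm D^{-1/3})pD$ lists.

**(A2)** Any two $k$-sets lie together in at most $D^{o(1)}$ options.

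**(A3)** The $t\times N$ matrix $M(s,B)=\mathbf 1[B\in L_s]/D-1/N$ satisfies $\|M\|^2\le(0.99+o(1))p$.

Property (A1) follows from symmetry and Chernoff's inequality. For (A2), the expected number of such options is at most $6D/\binom{n-k}k\le1$. By (T1), whp only $O(k^2)$ groups contribute for any pair.

For (A3), the rows $v_s$ of $M$ are independent, $\|v_s\|^2\le1/D$, and
$$\mathbb E\,v_sv_s^{\mathsf T}=(\mathsf K-\mathbf 1\mathbf 1^{\mathsf T}/N)/N.$$
Here $\mathsf K$ is the Markov kernel that replaces $\mathrm{Bin}(h,1/2)$ random points of a set by random outside points. Suppose two sets differ by a transposition $(x\,y)$, and couple their moves by this transposition. They coalesce if neither $x$ nor $y$ lies in the new set, which has probability at least $\frac h{2k}(1-\frac h{2k})\ge0.01$. Otherwise they remain equal or adjacent in the Johnson graph. So $\mathsf K$ contracts Lipschitz constants on that graph by a factor $0.99$, and its nontrivial eigenvalues have modulus at most $0.99$. Now (T3) gives (A3).

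Fix such a template.

### 4.2 Filling the clusters

Place each unpinned $k$-set independently in $R$, $R'$ or $R''$, with probabilities $p-p^2$, $p^2$ and $1-p$.

Define a 4-uniform hypergraph $H$ on the clusters and the members of $R''$. An option lying in $R''$ gives an edge consisting of its cluster and its sets. If the cluster has two columns, keep this edge only with probability $1-p$, and add a new private vertex to it. Whp:

- $|R|=(1+o(1))t$, and $|L_s\cap R|=(1+o(1))pD$ and $|L_s\cap R'|\le2p^2D$ for all $s$;
- every cluster has at least $p^6D/2$ options lying in $R'$;
- every cluster and every member of $R''$ has degree $(1+O(D^{-1/3}))(1-p)^3D$ in $H$;
- the submatrix $M_R$ with columns in $R$ satisfies $\|M_R\|^2\le(0.99+o(1))p^2$.

The first three statements follow from the Chernoff and McDiarmid inequalities, using (A1) and (A2). The last follows from (T3) and (A3), since each column of $M$ has squared norm at most $3p/D$.

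Apply (T4) to the sets $L_s\cap R''$ and, for each $k$-set $B$, to the set of clusters having $B$ in some option. For an absolute $\gamma'>0$, the matching misses at most $D^{1-\gamma'}$ elements of each. Fill the matched clusters accordingly.

For each remaining cluster choose a uniformly random option lying in $R'$. The collisions involving a given cluster have total probability $O(D^{1-\gamma'}/(p^6D))=o(1)$. By (T2) we can avoid all collisions.

### 4.3 Filling the exchange positions

Let $V$ be the family of unused sets. Then $|V|=t$, $R\subseteq V$, and $|L_s\cap(V\setminus R)|=o(pD)$ for all $s$. Let $P_s$ be uniform on $L_s\cap V$. Conditions 1 and 2 of Lemma 3 hold with $\varepsilon=10^{-3}$, by (A1).

For condition 3, take $X\subseteq V$ with $|X|\le t/2$. Put
$$X_0=X\cap R,\qquad\alpha=|X_0|/|R|\le\tfrac12+o(1),\qquad\mu_s=|L_s\cap X_0|/|L_s\cap R|.$$
Applying $M_R$ to $\mathbf 1_{X_0}-\alpha\mathbf 1_R$ gives
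$$\sum_s(\mu_s-\alpha)^2\le(0.99+o(1))(1-\alpha)|X_0|.$$
Since $\sum_s\mu_s=(1+o(1))|X_0|$, it follows that
$$\sum_s\mu_s(1-\mu_s)\ge(0.01(1-\alpha)-o(1))|X_0|\ge|X_0|/250.$$

If $\mu_s\le1/4$, then $\min\{P_s(X),1-P_s(X)\}=(1-o(1))\mu_s+P_s(X\setminus R)$. There are at most $5|X|$ other indices $s$, and for them the minimum is at least $\mu_s(1-\mu_s)+P_s(X\setminus R)-o(1)$. So the sum of the minima is at least
$$|X_0|/250+|X\setminus R|-o(|X|)\ge3\varepsilon|X|.$$
Lemma 3 assigns the unused sets to the exchange positions, completing the ordering. ∎

## 5. Proof of Theorem 1 for $n>2^{\sqrt k}$

Now $k=n^{o(1)}$, so $n^{O(1)}k^{O(k)}=n^{o(k)}$. The ground set is $\mathbb Z_n$, and $G$ is the dihedral group of the $2n$ maps $x\mapsto\pm x+t$. A non-identity element fixes at most two points, and exactly two elements map a given point to a given point.

A $k$-set is *special* if its stabiliser is nontrivial, and *regular* otherwise. We construct two base sequences that together contain one set from each regular orbit, and then concatenate their images under $G$. Absorbers insert the special sets.

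### 5.1 Preliminaries

A special set is a union of cycles of some $g\ne1$, at most two of which are singletons. By choosing $g$, then $A\cap B$, then the remaining cycles, we obtain:

**(1)** For every $k$-set $B$, at most $n^{j/2+o(k)}$ special sets $A$ have $|A\setminus B|=j$.

So there are at most $n^{k/2+o(k)}$ special sets, and the number of regular orbits is
$$N_0=(1+O(k^2/n))\,\frac{n^{k-1}}{2\,k!}.$$

Call a family of disjoint sets of size at most $k$ *generic* if no 20-set has images under $G$ inside three different members. Then:

**(2)** For a generic family, each orbit contains at most $k^{22}$ sets that share 20 points with some member.

To check genericity we use the following union bound.

**(3)** Consider at most $n^2$ pairs $(S,S')$ of random sets of size at most $k$. Suppose that, given $S$, each 20-set lies in $S'$ with probability at most $n^{-10}$. Then whp there is no such pair and no $g\in G$ with $|gS\cap S'|\ge20$.

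Say that a $k$-set $B'$ is *related* to $B$ if $|B'\cap(g_1B\cup g_2B)|\ge0.9k$ for some $g_1,g_2\in G$. This depends only on the two orbits. At most $n^{0.1k+o(k)}$ sets are related to a given $B$.

**Lemma 5.** Let the random $k$-set $B$ consist of a fixed nonempty set $S$ and one point, chosen uniformly and independently, from each of $t$ disjoint pairs outside $S$.

(a) Each orbit contains at most $4k$ possible values of $B$.

(b) $B$ is special with probability at most $16k2^{-t/2}$.

(c) Suppose the pairs have the form $\{x,\iota x\}$ for a reflection $\iota$. Let $B'$ consist of the $t$ unchosen points and a fixed set $S'\ne\iota S$ disjoint from $S$ and the pairs. Then $B'\in GB$ with probability at most $16k2^{-t/2}$.

*Proof.* At most $4k$ elements of $G$ map a given point into a given set of size at most $2k$. This proves (a), and leaves at most $4k$ elements $g$ to consider in (b) and (c). In (c), neither $1$ nor $\iota$ can map $B$ to $B'$.

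Fix $g$ and take one point $x$ from each pair. In (b), the condition $x\in B\Leftrightarrow gx\in B$ is an affine equation over $\mathbb F_2$ in the random choices. So is the condition $x\in B\Leftrightarrow gx\in B'$ in (c). For all but four pairs, the equation is either inconsistent or involves that pair's variable and at most one other. A consistent system therefore has rank at least $(t-4)/2$. ∎

### 5.2 Lists and their expansion

Put $J=k^5$ and $\iota_e(x)=e-x$ for $e\in\{0,1\}$. Throughout, $c$ ranges over $\{\pm1,\dots,\pm J\}$. Given $(c,e)$, define the following.

- A *twin pair* is a 2-set $\{x,\iota_ex\}$.
- A *lock* is a 2-set $\{u,v\}$ with $u+v=e-c$ and neither point fixed by $\iota_e$. Its points lie in different twin pairs.
- A *list* is specified by a lock and $k-2$ further twin pairs. It consists of the $2^{k-2}$ sets formed by the lock and one point from each of these pairs.

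An *incidence* of an orbit $O$ is a list $L$, together with its parameters $(c,e)$ and a member of $L\cap O$.

Let $B$ be regular. For distinct $u,v\in B$, call $(\{u,v\},c)$ *admissible* if the reflection $x\mapsto u+v+c-x$ maps $B$ to a set disjoint from $B$. For each $\{u,v\}$, at most $k^2$ values of $c$ are inadmissible.

The incidences of $GB$ correspond four-to-one to the admissible pairs. Indeed, for any $d\in\mathbb Z_n$ the equation $2t-e=d$ has exactly two solutions $(t,e)\in\mathbb Z_n\times\{0,1\}$. Hence an admissible pair gives two incidences with parameter $c$ by translating $B$, and two with parameter $-c$ by reflecting $B$.

Under this correspondence, changing the choice in one twin pair becomes a *flip*: a point $x\in B\setminus\{u,v\}$ is replaced by $u+v+c-x$.

**Lemma 6.** Let $\mathcal X$ be a nonempty family of at most $N/2$ $k$-sets. Choose $B\in\mathcal X$, distinct $u,v,x\in B$, and $c$ uniformly at random. Then the probability $\theta$ that the flipped set is not in $\mathcal X$ is $\Omega(1/k)$.

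*Proof.* Let $f:\mathbb Z_n^k\to\{0,1\}$ indicate the tuples whose entries form a member of $\mathcal X$, and let $\alpha=\mathbb Ef\le1/2$. For a permutation $\varphi$ of $\mathbb Z_n^k$, put $d(\varphi)=\Pr(f\ne f\circ\varphi)$. This is subadditive under composition and unchanged by inversion.

Let $\varphi_c$ replace $x_1$ by $x_2+x_3+c-x_1$. The average of $d(\varphi_c)$ is $2\alpha\theta$, so $d(\varphi_c)+d(\varphi_{c+1})=O(\alpha\theta)$ for some $c$. As $f$ is symmetric, the same holds for any three distinct coordinates. Composing two such maps shows that $d=O(\alpha\theta)$ for each of the maps
$$x_i\mapsto x_i+1,\qquad x_i\mapsto x_i+x_j-x_l\qquad(i,j,l\text{ distinct}).$$

Fix $x_3,\dots,x_k$ and put $y=x_1-x_3$, $z=x_2-x_3$. Each generator in (T5) is a product of at most three of these maps or their inverses. By the spectral gap, averaged over $x_3,\dots,x_k$, resampling $(x_1,x_2)$ changes $f$ with probability $O(\alpha\theta)$. The same holds for every pair of coordinates. Resampling all coordinates, two at a time, gives $2\alpha(1-\alpha)=O(k\alpha\theta)$. ∎

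### 5.3 Absorbers

We use the parts $X_i,Y_i$ of Section 3. An *absorber* consists of a switch and two *runs*, joined by two shaken connectors. One run has a stage for each odd $j<m$, and the other for each even $j<m$, in increasing order.

Stage $j$ starts with upper line $(X_j,X_{j+1},\dots,X_{j-1})$, with indices modulo $m$, and with $Y_j$ last in the lower line. It performs an exchange, swaps the last two upper entries, repeats the round, and rotates the lower line once. The next stage starts with a copy of the resulting round. The initial lower line is chosen so that each rotation brings the required $Y_{j+2}$ to the end. In each round one of the two lines rests, and we shake with its points.

The exchange position of stage $j$ may hold $A_j$ or $C_j$. So the absorber has two states.

- *Off:* the switch is short, and the exchange positions hold $A_1,\dots,A_{m-1}$.
- *On:* the switch is long, and the exchange positions hold $C_1,\dots,C_{m-1}$.

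In both states these positions contain each of the *pinned* sets $A_j,C_j$ ($j<m$) once. The on state also contains the *target* $A_m$. The off state has length $n^{O(1)}$, congruent to $-1$ modulo $m$.

In each stage the upper line advances by two and the lower line by one. A run has at most $m/2$ stages, so each $X_i\cup Y_l$ is a column $O(1)$ times in it. A candidate in a run determines its two parts, as those in which it has more than $2h$ points. With Lemma 4(a), this gives:

**(4)** Each $k$-set is a candidate at $O(k)$ shaken positions of an absorber. Each candidate shares at least 20 points with some part.

Take one absorber for each special orbit, with a representative of that orbit as its target. Add fewer than $m$ further absorbers, with arbitrary special targets, so that their total number is congruent to $-N_0$ modulo $m$. These extra absorbers will always be off.

Embed the absorbers in $\mathbb Z_n$ one at a time. For each, use a uniformly random labelling that takes $A_m$ to the target, conditioned on two events:

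(i) no $g\in G$ maps 20 points of one part into another, unless the two parts are $X_m$ and $Y_m$;

(ii) no pinned set is related to a special set or to a pinned set of an earlier absorber.

These events hold together with probability at least $1/2$, whatever the earlier choices. For (i), use (3). For (ii), at most $n^{0.6k+o(k)}$ sets are forbidden, while each pinned set has at least $2k/3$ uniformly random points outside the target.

By (i), the parts form a generic family. Also, if $B,B'$ are distinct pinned sets of one absorber, then $B'$ contains a part not in $B$, and $g_1B\cup g_2B$ covers at most 76 points of that part. Therefore:

**(5)** All pinned sets are regular. Of any two, at least one is not related to the other. In particular, they lie in distinct orbits.

### 5.4 Sweeps

Sweeps make up almost all of the base sequences. Their purpose is to present almost every list equally often. Put
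$$q=\lfloor n^{0.99}\rfloor,\qquad a=\lfloor n/4q\rfloor-1,\qquad z=\lfloor(a-n^{0.005})/k\rfloor .$$
For each $(c,e)$ we perform $k^3$ independent copies of the following construction, called *eras*. There are $E=4Jk^3$ eras in all.

**Batches.** Regard the locks as the edges of a multigraph on the twin pairs. All but at most six points lie in exactly one lock, so this multigraph consists of $O(1)$ paths and some cycles. The points of a cycle form a set invariant under translation by $c$. So there are at most $J$ cycles, each with at least $n/2J$ edges.

Delete a random edge from each cycle, and split the remaining edges into two matchings by alternating along paths. Everything below is done for each of the two matchings.

The matching misses $O(J)$ twin pairs. For each of these, remove a different random edge of the matching, and join the missed pair to one end of that edge. Represent the new edge by a *false lock*, any 2-set with one point in each of its ends. Lists with a false lock are defined as before.

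Now choose $a$ disjoint *batches* of $q$ edges uniformly at random. Split the twin pairs of each batch into two *classes* of size $q$, separating the ends of each edge. At most $8q$ points lie in no batch; call them *spare*.

**Types.** A *type* consists of one batch and a set of $k-2$ classes from other batches. We make
$$T=\Big\lfloor\frac{qa}{2z}\binom{2a-2}{k-2}\Big\rfloor$$
*sweeps*. Each independently receives $2z$ types, as follows.

Suppose a type takes both classes from exactly $j$ of the other batches. A *complement* of it consists of a new batch, both classes of $j$ further new batches, and the $k-2-2j$ classes that the type leaves in its half-used batches. A type and its complement use up exactly $k$ batches.

Sample $z$ independent values of $j$, each distributed as for a uniformly random type. Choose $z$ complementary pairs with these values, on disjoint sets of batches, uniformly at random. Each of the $2z$ types is then uniformly distributed. So the number of sweeps receiving a given type is binomial with mean $q-O(1)$. Whp all these numbers, in all eras, are $q\pm q^{2/3}$.

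**Tubes.** Each type of a sweep occupies a *tube* of $2q$ consecutive columns, divided into $q$ *boxes* of two adjacent columns.

- In rows 1 and 2, box $b$ holds the $b$-th lock of the batch on the left and its image under $\iota_e$ on the right.
- Each of rows $3,\dots,k$ holds one class, with one twin pair in each box.
- For each type, fix in advance the class in row 3, a numbering of that class by $\mathbb Z_q$, and a uniformly random $\sigma\in\mathbb Z_q$. In the $i$-th tube of this type, box $b$ holds twin pair $b+\sigma+i$ in row 3.
- In rows $4,\dots,k$, the twin pairs start in independent uniformly random orders.

A sweep consists of $q^{k-3}$ *stays*, during which its tubes do not change. A stay lasts $\tau+2$ or $\tau+3$ rounds, where $\tau<2^k$ is fixed in Section 5.5. Between stays, one of rows $4,\dots,k$ is rotated twice within each tube, following the odometer on $\mathbb Z_q^{k-3}$. This shifts that row by one box and creates one intermediate *transit* round.

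In each stay, each box determines a list, and we say that this list *occurs*. In all but the first and last rounds of the stay, we allow any swaps of twin pairs in rows $3,\dots,k$. The box can then hold $(B,\iota_eB)$ for any $B$ in its list.

In the first and last rounds of a stay, and in transit rounds, we allow twin swaps in only $h$ of these rows, avoiding the row being rotated. In the first and last rounds this gives *reduced lists* of size $2^h$. All these swaps are legal, because a swapped point lies in the same box in the adjacent rounds.

**The buffer.** The remaining $W=m-4zq=n^{0.995+o(1)}$ columns form the *buffer* of the sweep. Let $a_0=a-kz$ be the number of unused batches, and put $u=\lceil W/4q\rceil$. Since $kW\le4q(a_0+2)$, we have $(k-1)u\le a_0$.

Give each of rows $2,\dots,k$ its own $u$ random unused batches, and fill it with $W$ random points from them, in random order. Fill row 1 with $W$ random points among all those still unused, in random order.

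Put $h_0=\lfloor(\log k)^2\rfloor$. Twenty rows of the buffer are fixed and unshaken. Four sets of $h_0$ further rows are fixed and used to shake the buffer, with $h_0$ pairs in place of $h$. Each pair lies within a row, and the parities of the round and column determine which set of rows is used. The other rows follow the odometer on $\mathbb Z_W^{k-20-4h_0}$, one step per round.

A sweep has at most $n^{0.99k+o(k)}$ rounds, so this odometer never repeats a state. Hence:

**(6)** Each $k$-set is a candidate at most once in a given buffer. Each candidate shares 20 points with a column of the first round of the sweep.

Finally, given all other choices, condition the random orders in each sweep on its first and last rounds being generic. By (3), applied to all pairs of columns not forming a box, this event has probability at least $1/2$.

Put $\Lambda=Ek(k-1)$.

**Lemma 7.** Whp every orbit meets $k^{O(1)}$ occurring lists, counted with multiplicity. Moreover, for every regular orbit $O$, the multiset of its incidences with occurring lists differs in $O(\Lambda/k^3)$ elements from $k^3$ copies of its incidences in Section 5.2. In particular, this multiset has size $(1+O(k^{-3}))\Lambda$.

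*Proof.* Fix an orbit $O$ and an era. There are $O(k^2)$ incidences of $O$ with the parameters of this era. Consider the list of one of them.

With probability $1-O(J/n)$, its lock survives in one of the two matchings. With probability $1-O(k^2/a)$, the lock then lies in a batch, and the other $k-2$ twin pairs lie in distinct classes of other batches. This determines a type. The list occurs exactly once for each tube of this type with the correct shift in row 3. With probability $1-O(q^{-1/3})$ there is exactly one such tube.

Also, some false lock lies in a member of $O$ with probability only $O(Jk^2/n)$, since members of $O$ have at most $k^2$ differences altogether.

So with probability at least $1-n^{-0.009}$, the era produces each required incidence of $O$ once and produces no others. By (T1), whp every orbit has at most $200k$ exceptional eras.

Whp every type has at most $2q$ tubes. Any era then produces $O(kJ)$ incidences of $O$, since each of its $O(J)$ false locks lies in at most $2k$ members of $O$. The total error is $O(k^2J)=O(\Lambda/k^3)$. Finally, by Section 5.2, a regular orbit has $4\binom k2(2J-O(k^2))$ incidences. ∎

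### 5.5 The base sequences

Call the sweeps and absorbers *pieces*, and list them as $\Pi_1,\dots,\Pi_\ell$. Choose independent uniformly random rounds $U_0,\dots,U_\ell$, called *hubs*, each conditioned on being generic. By (3), this conditioning at most doubles probabilities for each hub.

Let $Q_0$ and $Q_1$ be the sequences
$$U_0\to\Pi_1\to U_1\to\dots\to\Pi_\ell\to U_\ell\to\iota_0U_0
\qquad\text{and}\qquad U_0\to\iota_1U_0,$$
where each arrow is a shaken connector. The hubs appear only as end rounds of these connectors. Choose the shaking so that the points used in the last round of $Q_e$, pulled back by $\iota_e$, avoid those used in the first rounds of $Q_0$ and $Q_1$.

We fix the lengths of the stays so that, with all absorbers off, $Q_0$ and $Q_1$ have total length exactly $N_0$. This involves no random choices, and the required congruence modulo $m$ was arranged in Section 5.3.

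There are $n^{0.01k+o(k)}$ sweeps, and everything outside them has length at most $n^{k/2+o(k)}$. The total number of stays is $2ETq^{k-3}$. Up to factors $1+O(n^{-0.004})$,
$$m\cdot2ETq^{k-3}\approx4Eq^{k-1}a\binom{2a-2}{k-2}\approx\frac{E\,n^{k-1}2^{2-k}}{(k-2)!}\approx\Lambda2^{3-k}N_0 .$$
Distributing the available rounds as evenly as possible among the stays therefore gives
$$\tau=(1+O(k^{-3}))\,2^{k-3}/\Lambda.\tag{7}$$

Positions in boxes during stays are *flexible*. Positions that are neither flexible nor pinned are *fillers*. For a filler in an absorber with target $A$, or in one of the two connectors attached to it, *discard* the candidates $B$ with $|B\setminus A|<h/10$. Two discarded candidates differ in fewer than $h/5$ swaps, so a random candidate is discarded with probability $e^{-\Omega(h)}$.

**Lemma 8.** Whp, for every orbit $O$, there are $k^{O(1)}$ pairs consisting of a filler and an undiscarded candidate of it in $O$.

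*Proof.* In a box in a transit round, each left candidate belongs to the box's preceding list. Each right candidate is the mirror image of a member of its next list. So Lemma 7 handles these positions.

By (2), (4), (6) and Lemma 4, any single connector, absorber or buffer contributes $k^{O(1)}$ pairs. It remains to show that only $O(k)$ of them contribute to $O$.

In each of the three cases below, we bound the sum of the probabilities of contributing by $n^{-0.003}$. The bounds hold conditionally on earlier pieces, provided that in the first two cases we treat odd and even pieces separately, so that no hub is shared. Then (T1) and a union bound over the at most $n^k$ orbits finish the proof.

*Connectors attached to sweeps.* Condition on the contents of all rows of the sweeps. If $B$ is a candidate, then by Lemma 4(b) at least $k-2h-6$ of its points lie in some column of the hub or in rows $4,\dots,k$ of the same column of the sweep's end round. This has probability at most $n^{o(k)}q^{-(k-2h-6)}\le n^{-0.9k}$. Sum over $B\in O$ and the $n^{0.01k+o(k)}$ sweeps.

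*Absorbers and their attached connectors.* Let the target be $A$, and let $|B\setminus A|=j\ge h/10$. The random labelling makes $B$ a candidate in the absorber with probability at most $n^{-j+o(k)}$. The same bound holds for the attached connectors, since at least $j-3$ points of $B\setminus A$ must lie in three consecutive columns of their end rounds. By (1), the sum over all absorbers and all $B\in O$ is at most
$$\sum_{j\ge h/10}n^{-j/2+o(k)}\le n^{-1}.$$

*Buffers.* Condition on the batches and the shifts $\sigma$. At the cost of a factor 2, ignore the conditioning on genericity. A position and an outcome of its swaps specify one cell in each row of the initial buffer. Given points $y_2,\dots,y_k$ occupy the specified cells of rows $2,\dots,k$ with probability at most
$$(4q(a-k))^{-(k-1)}\le2n^{1-k}.$$
Conditional on this, a non-spare point $y_1$ is still unused when row 1 is filled with probability at most $\max(2a_0/a,\,2/u)\le n^{-0.004}$. The second term covers the case that $y_1$ shares a batch with some $y_i$. An unused point occupies the specified cell of row 1 with probability at most $1/W$.

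For each $y_1$, at most $2\,k!$ tuples $(y_1,\dots,y_k)$ form a member of $O$. There are at most $8q$ spare points. So the specified cells form a member of $O$ with probability $O(k!\,n^{1-k}n^{0.996}/W)$. All buffers together have at most $WN_0/m$ positions, each with at most $4^{h_0}=n^{o(1)}$ candidates. The sum is at most $n^{-0.004+o(1)}$. ∎

Fix a construction satisfying Lemmas 7 and 8.

### 5.6 Choosing the fillers

Partition every occurring list and every reduced list into *blocks* of between $k^4$ and $2k^4$ sets. Two orbits *clash* if they are equal or meet a common block. By Lemmas 5(a) and 7, each orbit clashes with $k^{O(1)}$ orbits.

Perform all swaps at fillers at random, with one variable for each two adjacent columns of a round. The bad events are:

1. a filler receives a discarded set, a special set, or a set in a pinned orbit;
2. the two columns of a box in a transit round receive sets in the same orbit;
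3. any other pair of fillers receives undiscarded sets in clashing orbits.

Any two candidates of one position are related to each other, so by (5) they meet at most one pinned orbit. By Lemma 5 and the bound on discarding, each event of the first two kinds has probability $o(1)$. Lemma 5(c) applies because the rotating row puts points of different twin pairs in the two columns.

For the third kind, fix a filler. Every candidate of any filler has probability at most $2^{-h_0}$. By Lemma 8, clashes with fillers independent of the fixed one have total probability at most $k^{O(1)}2^{-h_0}$. At most two other fillers share a variable with it. Such a pair lies in a shaken interval of at least three columns, so one of the two has a variable that does not affect the other. Exposing that variable last gives the same bound.

Since $k^{O(1)}2^{-h_0}=o(1)$, (T2) gives a choice avoiding all bad events. The fillers and pinned sets now lie in distinct regular orbits. Let $V$ be the set of remaining regular orbits.

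Each block meets at most two filler orbits. Each list meets at most one pinned orbit, since its members are related to each other. By Lemma 5(a) and (b):

**(8)** In every occurring or reduced list, the proportion of sets whose orbit is not in $V$ is $O(k^{-3})$.

### 5.7 Choosing the flexible sets

Create two *slots* for each box in each round of each stay. The number of slots is the number of flexible positions, which is $|V|$. For a slot $s$, let $P_s$ be the distribution of the orbit of a uniformly random member of its list, or of its reduced list in the first and last rounds of a stay.

We check Lemma 3 with $\varepsilon=k^{-2}$. Condition 1 is (8). By Lemma 7 and (7), every $O\in V$ satisfies
$$\sum_sP_s(O)=(1+O(k^{-3}))\,\Lambda\cdot2\tau\cdot2^{2-k}+k^{O(1)}2^{-h}=1+O(k^{-3}),$$
where the second term accounts for reduced lists. This is condition 2.

For condition 3, let $X\subseteq V$ with $0<|X|\le|V|/2$, and let $\mathcal X$ be the union of these orbits. Count the triples consisting of an occurring list $L$, a set in $L\cap\mathcal X$, and a twin pair whose swap takes this set out of $\mathcal X$. Only a proportion $O(k^{-3})$ of flips are inadmissible. So by Lemmas 6 and 7, the number of triples is at least
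$$(\Omega(1/k)-O(k^{-3}))\,(k-2)\Lambda|X|.$$
One list accounts for at most $(k-2)\min\{|L\cap\mathcal X|,|L\setminus\mathcal X|\}$ triples. Hence
$$\sum_s\min\{P_s(X),1-P_s(X)\}\ge2\tau\,2^{2-k}\cdot\Omega(\Lambda|X|/k)=\Omega(|X|/k)\ge3\varepsilon|X|.$$

Lemma 3 now gives each slot a set from its list, so that these sets represent every orbit in $V$ exactly once.

### 5.8 The cyclic ordering

For each $g\in G$, take the images $gQ_0$ and $gQ_1$, with the following choices.

Suppose the two slots of a flexible box, in an era with reflection $\iota_e$, received $B$ and $B'$. In $gQ_0$, fill this box with $(gB,g\iota_eB)$ if $g$ is a translation, and with $(gB',g\iota_eB')$ if $g$ is a reflection. As $g$ varies, every member of $GB$ and of $GB'$ appears once. The same is true of every filler orbit and pinned orbit.

For each special set $A'$, take the absorber assigned to its orbit, with target $A$. Choose one $g$ with $gA=A'$, and turn this absorber on in $gQ_0$. All other copies of absorbers stay off.

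The resulting $4n$ sequences are good, and together they contain every $k$-set exactly once.

The sequence $gQ_e$ leads from the round $gU_0$ to the round $g\iota_eU_0$. The digraph on $G$ with arcs $g\to g\iota_0$ and $g\to g\iota_1$ is connected, and all its in-degrees and out-degrees equal 2. Concatenate the sequences along an Euler tour. At each junction the two rounds agree before shaking and use disjoint points for shaking. The cyclic sequence is therefore good. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

By Theorem 1, it suffices to treat each fixed $k\ge2$ as $n\to\infty$; the case $k=1$ is trivial. Fix an integer $b\ge3$ and $\eta>0$. Split the ground set into $a=kb$ classes whose sizes differ by at most one.

List the $a!$ orderings of the classes cyclically, so that consecutive orderings differ by an adjacent transposition (the Steinhaus–Johnson–Trotter order). Repeat this list
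$$\Big\lceil\frac{(1+\eta)\,a\binom nk}{n\,b\,a!}\Big\rceil$$
times. Cut each ordering into $b$ consecutive *bins* of $k$ classes. Two bins containing the same class have at least $b-2$ bins between them.

The *profile* of a $k$-set records how many points it has in each class. Distribute the sets of each profile as evenly as possible among the bins containing all the classes that they meet. There are boundedly many profiles. By symmetry, each bin receives $(1+o(1))\,n/((1+\eta)a)$ sets. The total degree of each of its classes in these sets has the same asymptotic value, and so is less than the size of the class.

We now use the switching argument behind Baranyai's theorem [1], as in Bryant [4]. Keep the number of sets of each profile in each bin fixed, and minimise the sum, over bins and points, of the squared degrees.

Suppose $x,y$ lie in one class and $\deg x\ge\deg y+2$ in some bin. For each $(k-1)$-set $S$ avoiding $x$ and $y$, draw an arc from the bin of $S\cup\{x\}$ to the bin of $S\cup\{y\}$. Our bin has larger out-degree than in-degree, so a directed path leads from it to a bin with larger in-degree than out-degree. Interchanging the two sets on each arc of this path preserves profiles and decreases the sum of squares, a contradiction.

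So within each bin, degrees in a class differ by at most one and have average less than one. Every bin is therefore a matching. Listing the bins in order gives
$$w(n,k)\ge(1-o(1))\,\frac{b-2}{(1+\eta)b}\cdot\frac nk .$$
Letting $b\to\infty$ and $\eta\to0$ proves the theorem. ∎
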